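\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem{definition}[lem]{Definition}
\newcommand{\wid}{\mathrm{wid}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\inte}{\mathrm{int}\,}
\newcommand{\coker}{\mathrm{coker}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}

\begin{document}

\title{Oda's Question for All but Finitely Many Polarized Smooth Toric Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

Oda asked whether the multiplication map $H^0(X,L_1)\otimes H^0(X,L_2)\to H^0(X,L_1\otimes L_2)$ is surjective when $L_1$ is ample and $L_2$ is nef on a smooth projective toric variety $X$. We prove that in dimension three it is surjective as soon as the degree of $L_1$ exceeds an absolute constant. Hence only finitely many polarized threefolds $(X,L_1)$ can give a negative answer. The same finiteness was previously known for one threefold at a time. We also give an affirmative answer, without exceptions, when the polytope of $L_1$ is three-dimensional of lattice width at most two. The proofs shrink this polytope toward its centroid and use a new criterion for a plane convex set to contain a lattice point of a given lattice polygon.

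\section{Introduction}

Let $L_1$ and $L_2$ be line bundles on a smooth projective toric variety $X$, the first ample and the second nef. Oda's question \cite{oda} is whether
\begin{equation}\label{sp}\Phi_{L_1,L_2}:H^0(X,L_1)\otimes H^0(X,L_2)\rightarrow H^0(X,L_1\otimes L_2)\end{equation}
is always surjective. If $M$ is the character lattice and $P_L$ the polytope of $L$, the question is whether
\[(P_{L_1}\cap M)+(P_{L_2}\cap M)=(P_{L_1}+P_{L_2})\cap M.\]

For surfaces the answer is affirmative by Fakhruddin \cite{fak}, and Haase, Nill, Paffenholz and Santos \cite{hnps} showed that smoothness is not needed there. In higher dimensions there are positive results for polytopes with long edges \cite{gub,hh}, for Picard number at most three \cite{rob}, and for combinatorial products of simplices (see \cite{cll} and its references). For threefolds the case $L_2=L_1^k$, that is, projective normality, was settled in 2026. Curtis and Liu \cite{cl} give a short proof, and credit the first proof to an AI-generated paper communicated to them by Micha\l ek. Their argument shows that $P_{L_1}\cap(m-P_{L_1})$ has lattice width at least four unless $m/2$ is near the boundary. No such bound holds for $P_{L_1}\cap(m-P_{L_2})$, since $P_{L_2}$ may have width one.

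For an arbitrary nef $L_2$ on a threefold, the closest earlier result is due to He \cite[Theorem 2]{he}. It says that for each fixed $X$ the map (\ref{sp}) is surjective for all $L_2$ once $L_1$ avoids a finite set depending on $X$, and that $\dim\coker\:\Phi_{L_1,L_2}$ is bounded in terms of $X$. This leaves room for exceptions on every one of the infinitely many smooth projective toric threefolds. We show that the exceptions are finite in number even when $X$ varies.

\begin{thm}\label{t1} There is an absolute constant $d_0$ with the following property. If $X$ is a smooth projective toric threefold and $L_1$ is an ample line bundle on $X$ of degree $(L_1^3)>d_0$, then $\Phi_{L_1,L_2}$ is surjective for every nef line bundle $L_2$.
\end{thm}

\begin{thm}\label{t2} Let $L_1$ be an ample line bundle on a smooth projective toric threefold. If $P_{L_1}$ has lattice width at most two, then $\Phi_{L_1,L_2}$ is surjective for every nef line bundle $L_2$.
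\end{thm}

Up to lattice equivalence there are finitely many three-dimensional lattice polytopes of bounded volume \cite{lz}. This gives the first two parts of the following corollary. The third follows from the second and He's bound for each fixed $X$.

\begin{cor} 1) Up to isomorphism, only finitely many polarized smooth toric threefolds $(X,L_1)$ admit a nef $L_2$ for which (\ref{sp}) is not surjective.

2) Oda's question has an affirmative answer on all but finitely many smooth projective toric threefolds, in particular on all those of sufficiently large Picard number.

3) On smooth projective toric threefolds $\dim\coker\:\Phi_{L_1,L_2}$ is bounded by an absolute constant.
\end{cor}

This falls short of a complete answer in dimension three. The constant $d_0$ comes from a compactness argument and is not computed, and we do not decide whether the finite exceptional set is empty.

\subsection*{Strategy of the Proof and Outline of the Paper}\hfill

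Put $P=P_{L_1}$ and $R=m-P_{L_2}$ with $m\in M$. We must find a lattice point in $P\cap R$ whenever this set is nonempty. We shrink $P$ toward a point $z$. If $z\notin R$, then at some moment the shrunken polytope just touches $R$ in a lattice plane, and the problem becomes two-dimensional. It can be solved there if the section of $P$ by that plane is large enough. Section 2 collects preliminaries and Section 3 proves Theorem \ref{t2}. In Section 4 we use smoothness to show that the sections are large enough, or nearly so, all the way from a facet to the centroid.

In Section 5 we take a sequence of counterexamples of growing volume and pass to a limit after rescaling. The polytopes $P$ stay narrow in zero, one or two independent lattice directions, and each case leads to a contradiction. The planar result used throughout, Theorem \ref{t3}, is proved in the final section.

\subsection*{Conventions and Notations}\hfill

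$M,N$: dual lattices of rank three; $\Delta$: a unimodular triangle;

$F_v(C)$, $F^v(C)$: the faces of a convex set $C$ on which the functional $v$ is minimal, resp. maximal;

$w_v(C)=\max_Cv-\min_Cv$, and $w_v=w_v(P)$;

$\wid(C)$: the lattice width of a lattice polytope $C$ in its own affine hull;

$D=P-P$: the difference body of $P$.

An \emph{edge vector} is a primitive lattice vector parallel to an edge. Normals of facets and edges of smooth polytopes are primitive and point inward. The \emph{length} of a segment of rational direction is measured in units of the primitive vector, whether or not its endpoints are lattice points. If $F$ is a facet of $P$ with normal $h$, its \emph{$t$-th layer} is $P\cap\{h=h(F)+t\}$.

\section{Preliminary Materials}

\subsection{Bad Pairs}\hfill

A lattice polytope $R$ is \emph{adapted} to $P$ if the normal fan of $P$ refines that of $-R$. The following facts are immediate, in dimension two as well as three.

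(A1) A set $A=\lambda P+\tau$ with $\lambda\geq0$ meets $R$ iff $\min_Ah\leq\max_Rh$ for all facet normals $h$ of $P$.

(A2) $F^v(R)$ is adapted to $F_v(P)$. In particular, a vector parallel to $F^v(R)$ is parallel to $F_v(P)$.

\begin{definition} A pair $(P,R)$ is bad if $P$ is a smooth three-dimensional lattice polytope, $R$ is adapted to $P$, and $P\cap R$ is nonempty but contains no lattice point.
\end{definition}

By an observation of Howard \cite[Lemma 3.1]{hnps}, the map (\ref{sp}) fails to be surjective iff $(P_{L_1},m-P_{L_2})$ is bad for some $m\in M$. We will produce lattice points with the following extension of the main theorem of \cite{hnps}. Curtis and Liu \cite{cl} use a variant of that theorem in which $C$ is a lattice polygon and the chords are lattice segments. Here neither is required.

\begin{thm}\label{t3} Let $G\subset\RR^2$ be a lattice polytope and $C$ a compact convex set meeting $G$. Suppose that for each primitive functional $\eta$ with $\dim F^\eta(G)=1$ there is an integer $j\leq\max_G\eta$ such that $C\cap\{\eta=j\}$ has length at least one. Then $C\cap G$ contains a lattice point.
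\end{thm}

When a primitive $\xi\in N$ has been fixed, we call its values \emph{levels}, call a set \emph{horizontal} if $\xi$ is constant on it, and write $C_t=C\cap\{\xi=t\}$.

\begin{lem}\label{slope} Let $R$ be adapted to $P$ and $\eta\in N_\RR$. Every slope of $s\mapsto\max_{R_s}\eta$ is a slope of $s\mapsto\min_{P_s}\eta$. For each $t\in\xi(R)$ the latter function has a slope $\mu$ such that $v=\eta-\mu\xi$ satisfies $F^v(R)\supseteq F^\eta(R_t)$. The face $F_v(P)$ is then not horizontal.
\end{lem}

\begin{proof} A number $\mu$ is a slope of the first function iff $F^{\eta-\mu\xi}(R)$ is not horizontal, and of the second iff $F_{\eta-\mu\xi}(P)$ is not horizontal. So the first assertion follows from (A2). For the second take a one-sided slope of the first function at $t$, or any slope of the second function if $R$ is horizontal.
\end{proof}

\subsection{Chords and Layers of Smooth Polytopes}\hfill

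Place a vertex of a smooth polytope $P$ at the origin, with edge vectors $u_1,u_2,u_3$ and dual coordinates $x_i$. If the edge along $u_3$ has length $\ell$, the edge vectors at its other end are $-u_3$ and $u_i+a_iu_3$ ($i=1,2$) with $a_i\in\ZZ$. Therefore
\begin{equation}\label{loc}0\leq x_3\leq\ell+a_1x_1+a_2x_2\;\text{ on }P,\qquad [u_i,\,u_i+(\ell+a_i)u_3]\subset P.\end{equation}
If $\ell<\wid(P)$, some $a_i$ is positive. The same applies to polygons, and we obtain the following.

\begin{lem}\label{two} If $P$ is smooth of dimension two or three and $\wid(P)\geq2$, then $2u\in P-P$ for every edge vector $u$.
\end{lem}

For the rest of this subsection $P$ is smooth, three-dimensional and $\wid(P)\geq3$. Let $F$ be a facet with first layer $K$. At each vertex $m$ of $F$ one edge vector $u(m)$ leaves $F$, and $K$ is the convex hull of the lattice points $m+u(m)$. Each edge of $F$ thus corresponds to a parallel edge of $K$, which may have length zero.

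\begin{lem}\label{layer} 1) If an edge of $K$ has length zero, the corresponding neighbor of $F$ is $\Delta$. Two consecutive edges of $K$ cannot both have length zero.

2) If $\eta$ is a nonzero integral functional on the plane of $F$ and $w_\eta(F)<\wid(P)$, then $w_\eta(K)>w_\eta(F)$.
\end{lem}

\begin{proof} In 1) the neighbor is a smooth triangle with an edge of length one. Two consecutive such edges would give a vertex in $K$ all of whose edges lead to $F$, so that $\wid(P)=1$. For 2) let the vertices $m,m'$ minimize and maximize $\eta$ on $F$, and extend $\eta$ integrally by $\eta(u(m))=0$. Then $m$ minimizes $\eta$ on $P$, and $w_\eta(K)\geq w_\eta(F)+\eta(u(m'))$. If $\eta(u(m'))\leq0$, then $m'$ maximizes $\eta$ on $P$, and $\wid(P)\leq w_\eta(F)$.
\end{proof}

\begin{lem}\label{low} Let $(P,R)$ be bad and let $h$ be the normal of $F$. If $G=F^h(R)$ meets $P$, it meets neither $F$ nor $K$.
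\end{lem}

\begin{proof} We apply Theorem \ref{t3} to $C=F$ or $C=K$. By (A2) each $\eta$ to be tested is the normal of an edge of $F$. The corresponding edge of $C$ is a suitable chord, unless $C=K$ and this edge is a lattice point $a$. In that case $\max_G\eta\geq\eta(a)+1$, since otherwise $G\cap K=\{a\}$. By Lemma \ref{layer} the neighboring facet is $\Delta$, and its own first layer is $k\Delta$ with $k\geq2$. That triangle has an edge in $F$, so it meets $K$ in a segment of length $k-1$, on which $\eta=\eta(a)+1$.
\end{proof}

We also need a slight improvement of Lemma \ref{two}.

\begin{lem}\label{strict} If $\wid(P)\geq5$, then $2.1\,u\in D$ for every edge vector $u$.
\end{lem}

\begin{proof} Suppose not. By (\ref{loc}) the edge has length one and some $a_i$ equals $1$. So some facet $F$ has coordinates in which the edge joins $(0,0)$ to $(1,0)$ and its two neighbors pass through $p=(0,1)$ and $p'=(2,1)$. By separation there is a functional $v=x-\alpha y$ with $|v|<2.1$ on all vectors of $D$ parallel to $F$. Exchanging the two ends of the edge replaces $\alpha$ by $1-\alpha$, so we assume $\alpha\geq\frac12$.

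If $p$ is a vertex, let $(1,k)$ be the next edge vector there, and otherwise put $k=\infty$. Define $k'$ at $p'$ symmetrically. Let $\ell_0,\ell_1,\ell_2$ be the lengths in $K$ of the given edge and of its neighbors through $p$ and $p'$. On the vector joining the ends of this chain, $v$ takes the value
\[\Lambda(\alpha)=\ell_0+\alpha\ell_1+(1-\alpha)\ell_2.\]

If $k\geq3$, then $F$ contains $(1,4)$ or $(0,2)$, so $w_v(F)\geq\min(1+3\alpha,2+\alpha)$. This is too large, so $k\leq2$. If $k=2$, then $(1,3)\in F$ gives $1+2\alpha<2.1$. If $k\leq1$, then $x-y$ takes its extreme values on $F$ at $p$ and $p'$, and Lemma \ref{layer} gives $\Lambda(1)\geq3$ and $\Lambda(0)\geq1$. As $(\ell_0,-\ell_1)\in D$ we have $\alpha\leq1$, and again $1+2\alpha\leq\Lambda(\alpha)<2.1$.

Thus $\alpha<0.55$, and the estimate that gave $k\leq2$ also gives $k'\leq2$. Now $2x-y$ takes its extreme values on $F$ at $p$ and $p'$, so it has width $4$ there. Lemma \ref{layer} gives $\Lambda(\frac12)\geq\frac52$. Hence $\Lambda(\alpha)\geq0.9\,\Lambda(\frac12)>2.1$, a contradiction.
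\end{proof}

\subsection{The Centroid}\hfill

By the classical inequality of Minkowski and Radon, a $d$-dimensional convex body $C$ with centroid $g$ satisfies
\begin{equation}\label{rad}g+\tfrac1{d+1}(C-C)\subseteq C.\end{equation}

\begin{lem}\label{tet} If a three-dimensional convex body $C$ is not a tetrahedron, then $z+\frac14(C-C)\subset\inte C$ for some $z$.
\end{lem}

\begin{proof} Let $T$ be the compact set of unit functionals $v$ with $v(g)-\min_Cv=\frac14w_v(C)$. If $0\notin\conv\,T$, move $g$ slightly in a direction on which all $v\in T$ are positive. Otherwise take a shortest relation $v_1+\dots+v_k=0$ among positive multiples of elements of $T$, so that $k\leq4$. The functions $s_i=v_i-\min_Cv_i$ are nonnegative on $C$ and have a constant sum $\Gamma$. Hence $w_{v_i}(C)\leq\Gamma$, while evaluation at $g$ gives $\Gamma=\frac14\sum w_{v_i}(C)$. So $k=4$ and each $s_i$ takes the value $\Gamma$ on $C$. Then $C$ is the tetrahedron $\{s_i\geq0\}$.
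\end{proof}

\section{Polytopes of Small Width and Proof of Theorem \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t2}] Suppose $(P,R)$ is bad and $\xi(P)=[0,w]$ with $w=\wid(P)\leq2$. All edge vectors satisfy $|\xi(u)|\leq1$; for $w=2$ this follows from Lemma \ref{two}. So the sections of $P$ and $R$ at integer levels are lattice polytopes. If $w=2$ and $1\notin\xi(R)$, we may assume $R\subset\{\xi\leq0\}$. Then $R_0$ is adapted to $P_0$ and Theorem \ref{t3} gives a contradiction.

In the remaining cases we may assume that $t=w-1$ lies in $\xi(R)$. Every non-horizontal face of $P$ meets level $t$. For any $\eta$, the functional $v$ of Lemma \ref{slope} therefore satisfies
\[\min_{P_t}v=\min_Pv\leq\max_Rv=\max_{R_t}v.\]
Hence $P_t$ meets $R_t$. If $F^\eta(R_t)$ is a segment, then by (A2) $F_v(P)$ is a facet, and it meets level $t$ in $F_\eta(P_t)$.

Case 1: $w=1$. If $P_0$ is a vertex we are done. If $P_0$ is an edge, each facet contains one of its endpoints or is horizontal, so each facet normal takes a value in $\{0,\pm1\}$ on its edge vector. By (A1) the endpoints of $P_0\cap R$ are then lattice points. If $P_0$ is a facet, any other facet meeting it does so in an edge because $P$ is simple, and Theorem \ref{t3} applies.

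Case 2: $w=2$. We apply Theorem \ref{t3} to $G=R_1$ and $C=P_1$. For a given $\eta$, the face $F_\eta(P_1)$ is a suitable chord unless it is a point $a$. In that case $a$ is a vertex of $P$. Its edge vectors $u_1,u_2$ in $F_v(P)$ and its third edge vector $u_3$ satisfy $\xi(u_1)=\xi(u_2)=-\xi(u_3)=\pm1$. The lattice polygon $P_1$ has edge vectors $u_1+u_3$ and $u_2+u_3$ at $a$, so it has a chord of length one on $\eta=\eta(a)+1$. Finally $\max_G\eta\geq\eta(a)+1$, as otherwise $P_1\cap R_1=\{a\}$.
\end{proof}

\section{Shrinking of Smooth Polytopes}

In this section $P$ is smooth with $\wid(P)\geq3$, and $F$ is a facet with normal $h$.

\subsection{Rounding Bodies}\hfill

\begin{definition} A convex set in a plane parallel to $F$ is thick if, for each edge of $F$ with normal $\eta$, it contains two segments of length one parallel to that edge on which the values of $\eta$ differ by one.

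A rounding body for $F$ is a compact convex set $S=-S$ in $h^\perp$ such that $\frac12u\in S$ for all edge vectors $u$ of $F$, and $G\subseteq(G\cap M)+S$ for all $G$ adapted to $F$.
\end{definition}

If two sections of $P$ parallel to $F$ are thick, then so is every section between them. The same holds for the property of containing a translate of a given $S$.

\begin{lem}\label{crit} Let $S=-S\subset h^\perp$ be compact and convex. It is a rounding body in each of the following cases.

a) $S$ is thick.

b) $S$ contains all the vectors $\frac12u$, some edge normal $\eta$ of $F$ satisfies $|\eta(u)|\leq1$ for all edge vectors $u$ of $F$, and $S\cap\{\eta=\frac12\}$ has length at least one.

c) $F=\conv(e_1,e_2,e_3)$ is unimodular and $S=S(y):=\conv\{\pm(e_i-y)\}$ for some $y\in F$.
\end{lem}

\begin{proof} Let $G$ be adapted to $F$ and $q\in G$.

a) For each edge normal $\eta$, symmetry and convexity show that the chords of $S$ with $|\eta|\leq\frac12$ have length at least one. So $\frac12u\in S$, and Theorem \ref{t3} applies to $C=q+S$, with $j$ an integer nearest to $\eta(q)$.

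b) The sections of $G$ at integer values of $\eta$ are lattice segments or lattice points. If $q$ is not on one of them, it lies on a segment joining two consecutive ones whose direction is a convex combination of two edge vectors with $\eta(u)=1$. The nearer end of this segment is in $q+S$. There a chord of $q+S$ of length at least one meets an integer section of $G$, so the two share a lattice point.

c) $G$ is a point or is tiled by lattice translates of $\pm F$. The set $S(y)$ contains $\frac12(e_i-e_j)$. So $e_i+S(y)$ contains the convex hull of $e_i$, $y$ and the midpoints of the two edges at $e_i$. These three sets cover $F$.
\end{proof}

We call $F$ a \emph{corner triangle} if $F=\Delta$ and its first layer is $2\Delta$.

\begin{pro}\label{round} If $F$ is not a corner triangle, then $\frac14(E-E)$ is a rounding body, where $E$ is either $F$ or its first layer $K$.
\end{pro}

\begin{proof} We use the following remark. If the chords of $E$ on $\eta=j$ and $\eta=j+2$ are nonempty and have total length at least $4$, then the chord of $\frac14(E-E)$ on $\eta=\frac12$ has length at least one.

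Case 1: $\wid(F)\geq3$. We verify a) for $E=F$. Let a given edge join $(0,0)$ to $(\ell,0)$, with neighboring edge vectors $(0,1)$ and $(b,1)$. Let $\varphi(j)$ be the length of $F\cap\{y=j\}$. If $b\leq0$, then $\ell\geq3$ and $\varphi(2)\geq\ell/3$, since $F$ reaches $y=3$. So $\varphi(0)+\varphi(2)\geq4$.

Let $b\geq1$. If the left neighbor ends at $(0,1)$ or $(0,2)$, the next edge vector is $(1,k)$ with $k\geq1$. The right side is symmetric. Hence $\varphi(2)\geq\ell+2b-2$, and $\varphi(0)+\varphi(2)\geq4$ unless $\ell=b=1$. In that case a vertex at $(0,1)$ with $k=1$ would give $|x-y|\leq1$ on $F$, which is excluded. All other possibilities give a point of $F$ with $y=3$ and $x\leq1$. By symmetry there is also one with $y=3$ and $x\geq3$. So $\varphi(1)+\varphi(3)\geq4$.

Case 2: $F$ is $\Delta$ or $2\Delta$. By Lemma \ref{layer} and the hypothesis, $K=k\Delta$ with $k\geq3$. Apply Case 1 to $K$.

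Case 3: $\wid(F)=2$ and $F\neq2\Delta$. Let $\eta(F)=[0,2]$. By Lemma \ref{two} we have $2u\in F-F$, and so $|\eta(u)|\leq1$, for all edge vectors. If $F_\eta(F)$ or $F^\eta(F)$ were a vertex, $F$ would be a proper lattice subpolygon of $2\Delta$ and would have width one. So the sections at $\eta=0,1,2$ have positive integer lengths $l_0,l_1,l_2$. By smoothness $2l_1-l_0-l_2$ is the number of vertices on $\eta=1$. If $l_0+l_2\geq4$, then b) holds for $E=F$.

Otherwise $l_1\leq2$, and $l_1=1$ is excluded by Lemma \ref{two}. Then $F$ is the square $[0,2]^2$ with a unimodular triangle cut off at one corner or at two opposite corners. Its normals are among $\pm x,\pm y,\pm(x-y)$. By Lemma \ref{layer}, $K$ has width at least $3$ for $x$ and $y$. The same holds for $x-y$: for the hexagon by Lemma \ref{layer}, and for the pentagon because $K$ contains three vertices of its bounding rectangle. Hence $K-K\supseteq3\Delta-3\Delta$ for a triangle $\Delta$ with the same edge directions, and a) holds for $E=K$ by Case 1.

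Case 4: $\wid(F)=1$ and $F\neq\Delta$. Now $F$ is a trapezoid of height one with parallel sides of lengths $l$ and $l+b$, where $b\geq0$. By Lemma \ref{layer}, $K$ has height $H\geq2$. Its parallel sections have lengths $k+bj$ for $0\leq j\leq H$, where $k\geq0$, and its other two edges have length $H$. So b) holds for $E=K$ if $k+b(H-1)\geq2$.

If $b=0$, then $k\geq2$. This follows from Lemma \ref{layer} when $l\leq2$, and from $k\geq\frac23l$ (as $w_h\geq3$) when $l\geq3$. The only case left is $b=1$, $k=0$, $H=2$. Then $l=1$ by Lemma \ref{layer} 1), and the normal of a lateral side has width $2$ on both $F$ and $K$. This contradicts Lemma \ref{layer} 2).
\end{proof}

\subsection{Corner Triangles}\hfill

\begin{pro}\label{corner} Let $F$ be a corner triangle.

1) The second layer contains a translate of $\frac98S$ for some rounding body $S$.

2) Suppose $N$ does not contain two independent functionals of width at most $4$ on $P$. Then there is a rounding body $S\subseteq\frac14(1+2/w_h)D$ with a translate in the first layer.
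\end{pro}

\begin{proof} The lattice distances $x_1,x_2,x_3$ from the three neighbors of $F$ sum to $1$ on $F$ and to $2$ on the first layer. So they are affine lattice coordinates in which $F=\conv(e_1,e_2,e_3)$, and the $t$-th layer lies in $\sum x_i=t+1$. The edge leaving $F$ at $e_i$ ends at $\ell_ie_i$ with $\ell_i\geq2$. As in (\ref{loc}), there are integers $a_{ij}$ such that
\[x_i\leq\ell_i+a_{ij}x_j+a_{ik}x_k\;\text{ on }P,\qquad se_i+e_j\in P\;\text{ for }0\leq s\leq\ell_i+a_{ij}.\]
Since $\ell_je_j\in P$, we have $2e_i+e_j\in P$ unless $\ell_i=\ell_j=2$ and $a_{ij}=-1$. In that case $[2e_i,2e_j]$ is an edge and $a_{ji}=-1$ too. Since $\wid(P)\geq3$, for each $i$ either $\ell_i\geq3$ or some $a_{ij}$ is positive.

For 1) we use $S(c)$ with $c=(\frac13,\frac13,\frac13)$, on which $|x_i|\leq\frac23$. For 2) we use $S(y)$ with all $y_i\leq\frac12$, so that $(1,1,1)-y+S(y)$ lies in the first layer. It is enough for 2) that the three vectors $d_i=4e_i-(1,1,1)$ lie in $D$. Indeed, take $p\in F^h(P)$ and put $\kappa=p/(w_h+1)\in F$ and $y=\frac14((1,1,1)+\kappa)$. As a vector, $p=(p-e_1)+(2e_1-e_1)\in2D$. Hence $4(e_i-y)=d_i-\kappa\in(1+2/w_h)D$.

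Case 1: all six points $2e_i+e_j$ are in $P$. Their convex hull contains $(1,1,1)+\frac32S(c)$, which gives 1). For 2), either $d_i=3e_i-(e_j+e_k)$ or $d_i=(3e_i+e_j)-(2e_j+e_k)$ writes $d_i$ as a difference of points of $P$.

Case 2: $[2e_2,2e_3]$ is an edge. Then $x_2+x_3\leq2+ax_1$ on $P$, where $a=a_{21}=a_{31}\geq1$. So $P$ contains
\[(2,1,0),\quad(2,0,1),\quad(1,s,0),\quad(1,0,s)\qquad(0\leq s\leq2+a),\]
and also the midpoints $(\frac12,\frac52,0)$ and $(\frac12,0,\frac52)$. The second layer therefore contains the trapezoid $\frac12\leq x_1\leq2$, $x_2,x_3\geq0$. This contains $(\frac54,\frac78,\frac78)+\frac98S(c)$, which gives 1).

We have $d_2=(1,3,0)-(2,0,1)\in D$, and likewise $d_3\in D$. Also $d_1\in D$ if $\ell_1\geq3$. If $a_{12}\geq2$, then $d_1=(4,1,0)-(1,2,1)\in D$, and similarly if $a_{13}\geq2$. Up to symmetry there remain the cases $\ell_1=2$, $a_{12}=1$, $a_{13}\in\{0,1\}$.

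If $a_{13}=1$, take $y=(\frac12,\frac14,\frac14)$. The vectors $4(e_i-y)$ are
\[(2,0,0)-(0,1,1),\qquad(1,3,0)-(3,0,1),\qquad(1,0,3)-(3,1,0),\]
and they lie in $D$.

If $a_{13}=0$, then $a\geq2$, because $a=1$ would give $|x_1-x_2|\leq2$ and $0\leq x_3\leq4$ on $P$. The facet $x_3=0$ has an edge from $(2,0)$ through $(3,1)$. Either this edge continues to $(4,2)$, or the next edge vector is $(k-1,k)$ with $k\geq1$. So $(3,2,0)\in P$, as it lies between $(0,2,0)$ and $(4,2,0)$, or between $(2,1,0)$ and $(2+k,1+k,0)$. Take $y=(\frac12,\frac12,0)$. The vectors $4(e_i-y)$ are $\pm(2e_1-2e_2)$ and $(1,0,4)-(3,2,0)$, and they lie in $D$.
\end{proof}

\subsection{Shrinking toward a Point}\hfill

\begin{pro}\label{shrink} Let $(P,R)$ be bad, and let $z$ be a point with $z\pm\frac12u\in P$ for all edge vectors $u$ of $P$. Suppose that $R$ misses $(1-\epsilon_1)P+\epsilon_1z$, where $0<\epsilon_1\leq1$. Then there is a facet $F$, with normal $h$, such that

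1) $G=F^h(R)$ is two-dimensional and meets the $t$-th layer of $F$, where $2\leq t<\epsilon_1(h(z)-h(F))$;

2) this layer is not thick and contains no translate of a rounding body for $F$.
\end{pro}

\begin{proof} Let $\epsilon<\epsilon_1$ be maximal such that $(1-\epsilon)P+\epsilon z$ meets $R$. Equality holds in (A1) for some facet normal $h$. So $G$ meets $F'=(1-\epsilon)F+\epsilon z$, which lies in the layer $C$ of height $t=\epsilon(h(z)-h(F))$. This height is an integer, and $t\geq2$ by Lemma \ref{low}.

Call a point \emph{$u$-good} if it lies on a segment of length one in $P$ parallel to $u$. The $u$-good points form a convex set which contains $z$ and the edges of $P$ parallel to $u$. So it contains the edges of $F'$ parallel to $u$. Since the pair is bad, no lattice point of $R$ is $u$-good, and no lattice segment in $R$ parallel to $u$ contains a $u$-good point.

Clearly $G$ is not a point. If $G$ were a segment parallel to $u$, then $F'$ would have two edges parallel to $u$ and all its points would be $u$-good. This proves 1).

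Suppose $C$ is thick, and let $\eta$ be a normal to be tested in Theorem \ref{t3}. The chord of $C$ through $F_\eta(F')$ has length at least one, and $\min_{F'}\eta\leq\max_G\eta$. By thickness the chord on $\eta=j$ also has length at least one for some integer $j$. By convexity so does the chord on $\eta=\min(j,\max_G\eta)$. Theorem \ref{t3} gives a contradiction.

Suppose $C\supseteq y+S$ for a rounding body $S$. Then $y\notin G$, and $y$ is $u$-good for every edge vector $u$ of $F$. Let $\mu<1$ be maximal such that $F''=(1-\mu)F'+\mu y$ meets $G$. By (A1) in the plane, some edge $F_\eta(F'')$ meets $F^\eta(G)$. If this edge is parallel to $u$, it consists of $u$-good points, while $F^\eta(G)$ is a lattice point or a lattice segment parallel to $u$. This is a contradiction.
\end{proof}

\begin{cor}\label{deep} If $(P,R)$ is bad, then $R$ meets $P+\tau$ for all $\tau\in\frac1{36}D$. In particular,
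\begin{equation}\label{dp}\max_Rv-\min_Pv\geq\tfrac1{36}w_v\qquad\text{for all }v\in N_\RR.\end{equation}
\end{cor}

\begin{proof} By (\ref{rad}) and Lemma \ref{two} the centroid $g$ of $P$ is an admissible $z$. For each facet, one of the layers $0,1,2$ contains a translate of $\frac98S$ for some rounding body $S$. This is Proposition \ref{corner} 1) for corner triangles, and follows from Proposition \ref{round} and (\ref{rad}) for the other facets. A layer of height $2\leq t<\frac19(h(g)-h(F))$ contains a translate of $\frac89$ times that layer. By Proposition \ref{shrink}, $R$ meets $\frac89P+\frac19g$. This set lies in $P+\tau$ because $g-9\tau\in P$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

\subsection{Passing to a Limit}\hfill

Suppose Theorem \ref{t1} is false. Then there is a sequence of bad pairs $(P,R)$ in which the lattice volume of $P$ tends to infinity. We omit the index of the sequence and pass to subsequences freely. The symbols $O(1)$ and $o(1)$ refer to this sequence. By Theorem \ref{t2}, $\wid(P)\geq3$.

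Using John's theorem, identify $M_\RR$ affinely with $\RR^3$ so that $P$ has centroid $0$ and $\mathbb B\subseteq D\subseteq\sqrt3\,\mathbb B$, where $\mathbb B$ is the unit ball. Then $\|v\|\leq w_v\leq\sqrt3\|v\|$, and the covolume of $M$ tends to zero. We may assume that $P$ converges to a convex body $\hat P$, with difference body $\hat D$. We may also assume that $R$ converges, in the sense of Kuratowski, to a nonempty closed convex set $\hat R$, which may be unbounded.

By Minkowski's second theorem the product of the successive minima of $N$ for the norm $w_v$ tends to infinity. So we may assume that exactly $r$ of them stay bounded and the others tend to infinity, where $r\in\{0,1,2\}$. We derive a contradiction for each $r$. For the standard facts from convexity and the geometry of numbers used here, see \cite{gru}.

Suppose $r\leq1$. If $F$ is a corner triangle, then $P$ has lattice volume at most $(w_h+1)^3/6$, so $w_h\to\infty$. By Propositions \ref{round} and \ref{corner}, every facet $F$ therefore has a rounding body $S_F$ with a translate in layer $0$ or $1$ such that, uniformly in $F$,
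\begin{equation}\label{sf}S_F\subseteq(\tfrac14+o(1))D.\end{equation}

\begin{claim}\label{fat} If $r\leq1$ and $\hat P$ is not a tetrahedron, then $\hat R$ has interior points.
\end{claim}

\begin{proof} By Lemma \ref{tet} the points $z$ with $z+\frac14\hat D\subset\inte\hat P$ form a nonempty open set. For such a $z$, eventually $z+S_F\subset P$ for all $F$. Then all layers between the first one and $z$ contain a translate of $S_F$. Proposition \ref{shrink} with $\epsilon_1=1$ shows that $z\in R$.
\end{proof}

\subsection{The Case $r=2$}\hfill

There is a surjection $\pi:M\to\ZZ^2$, with kernel $\ZZ f$, such that $\pi(P)$ has bounded diameter. In particular $P$ has boundedly many vertices and facets. The maximal length $\Lambda$ of a fiber of $P$ tends to infinity, so eventually $f\in\frac1{36}D$.

First, $R$ has a lattice point over some $b\in\pi(P)$. Otherwise $(P,R-kf)$ would be bad for the largest integer $k$ such that $R-kf$ meets $P$. By Corollary \ref{deep}, $R-kf$ would meet $P+f$, against the choice of $k$. We show that the fibers $P_b$ and $R_b$ share a lattice point.

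Call a facet \emph{lower} if its normal has $h(f)>0$ and \emph{upper} if $h(f)<0$, and put $\bar h=h/h(f)$. Suppose two such facets, with normals $h$ and $h'$, share a vertex. Then $\bar h-\bar h'$ vanishes on $f$ and is bounded on the three edge vectors at that vertex. The projections of these vectors are bounded and generate $\ZZ^2$, so $w_{\bar h-\bar h'}=O(1)$. The lower facets project to a subdivision of $\pi(P)$, so this bound holds for any two lower facets. Hence for each lower facet, $\bar h=\min_P\bar h+O(1)$ on all lower facets. The symmetric statement holds for upper facets.

If a lower and an upper facet met, these estimates would give $\Lambda\leq w_{\bar h}=O(1)$. So no fiber of $P$ is a point. The fibers over the vertices of $\pi(P)$ are then edges, all fibers have length at least one, and $P_b$ contains a lattice point.

By (A1) the top point of $R_b$ maximizes $h$ on $R$ for some lower facet normal $h$. By (\ref{dp}) it lies at least $\frac1{36}\Lambda-O(1)\geq1$ above the bottom point of $P_b$. Symmetrically, the top point of $P_b$ lies at least $1$ above the bottom point of $R_b$. So either one of $P_b,R_b$ contains the other, or they overlap in a segment of length at least one. In both cases they share a lattice point, a contradiction.

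\subsection{The Case $r=0$}\hfill

Now $\wid(P)\to\infty$, and by transference the covering radius of $M$ tends to zero. By Corollary \ref{deep}, $\hat R$ meets $\inte\hat P$. If $\hat R$ had interior points, $P\cap R$ would eventually contain a fixed ball and hence a lattice point. So $\hat R$ lies in a plane $H$, and $\hat P$ is a tetrahedron by Claim \ref{fat}.

Choose $z\notin H$ so close to $0$ that $z+\frac1{4.1}\hat D\subset\inte\hat P$. If $\hat P$ has a facet $\Theta$ parallel to $H$, we also require
\begin{equation}\label{th}z+\tfrac14(\Theta-\Theta)\subset\inte\hat P.\end{equation}
This can be arranged. The parallel section through a point between $0$ and the centroid of $\Theta$ is a homothetic copy of $\Theta$ with ratio greater than $\frac34$ and with that point as centroid. So (\ref{rad}) gives (\ref{th}) near that point.

Eventually $z\notin R$, and $z\pm\frac12u\in P$ for all edge vectors by Lemma \ref{strict}. Let $F$ and $G$ be given by Proposition \ref{shrink} with $\epsilon_1=1$. Let $\gamma$ be the covolume of $M\cap h^\perp$ and put $\delta=\frac1{200}$.

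Suppose first that $\gamma\leq\delta^2$. With $u$ running over the edge vectors of $F$, put
\[S'=\conv\{\pm\tfrac12u\}+\delta(\mathbb B\cap h^\perp).\]
By Lemma \ref{strict}, $S'\subseteq(\frac1{4.2}+\delta)D\subseteq\frac1{4.1}D$, so $z+S'\subset P$. The set $S'$ is thick. Indeed, if $\|u\|\geq\delta$, consecutive lattice lines parallel to $u$ are at distance at most $\delta$. If $\|u\|<\delta$, then $S'$ contains the points $\pm\frac12u'\pm\frac12u$, where $u'$ belongs to an adjacent edge. On the other hand $F$ is thick unless $F=\Delta$, in which case its first layer is thick. So all layers from the first up to $z$ are thick, contradicting Proposition \ref{shrink}.

Hence $\gamma>\delta^2$ along the sequence. Write a point $y\in G\cap P$ as a convex combination of three vertices of $G$. One of them has weight at least $\frac13$, so $G\supseteq y+\frac13\conv(0,u,u')$, where $u,u'$ are the edge vectors at that vertex. These vectors lie in $D$ and span a triangle of area at least $\frac12\delta^2$. As $\hat R\subseteq H$, the planes $h^\perp$ converge to the direction of $H$. The facet $F$ also has area at least $\frac12\delta^2$, so $\hat P$ has a facet $\Theta$ parallel to $H$. The vectors of $\hat D$ parallel to $H$ form $\Theta-\Theta$. By (\ref{sf}) and (\ref{th}), eventually $z+S_F\subset P$. This again contradicts Proposition \ref{shrink}.

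\subsection{The Case $r=1$}\hfill

There is a primitive $\xi\in N$ with $\xi(P)=[0,w]$, after shifting the levels by an integer, where $w\geq3$ is constant. All integral functionals which are not multiples of $\xi$ have width at least $\Omega$, where $\Omega\to\infty$. The shortest vector of $N/\ZZ\xi$ tends to infinity, so the covering radius of $M\cap\xi^\perp$ tends to zero. We may assume that the horizontal plane is fixed and that $\xi(R)\cap[-1,w+1]$ is constant. We identify horizontal sections with their orthogonal projections to that plane.

\medskip
\emph{Step 1. The sections vary almost linearly.} Let $\eta$ be a unit functional orthogonal to $\xi$. The function $t\mapsto\min_{P_t}\eta$ is convex, has bounded slopes and breaks only at integers. Suppose its slope jumps from $\mu$ to $\mu'$. Then some vertex, at a level strictly between $0$ and $w$, minimizes both $v=\eta-\mu\xi$ and $\eta-\mu'\xi$ on $P$. Two of its edge vectors satisfy $\xi(u_1)>0>\xi(u_2)$. So $v(u_1)\geq\mu'-\mu$, and the coordinate $x_1$ dual to $u_1$ is not a multiple of $\xi$. Since $v-\min_Pv\geq v(u_1)x_1$ on $P$, we get
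\[(\mu'-\mu)\,\Omega\leq w_v=O(1).\]
(A similar estimate inside one smooth cone underlies the width lemma in \cite{cl}.) Thus all slopes agree up to $o(1)$, uniformly in $\eta$.

Put $A=\frac1w\hat P_0$ and $A'=\frac1w\hat P_w$. Comparing support functions and using Lemma \ref{slope}, we obtain
\begin{equation}\label{lin}\hat P_t=(w-t)A+tA',\qquad d_H(R_{t+s}-sA',\,R_t-sA)=o(1).\end{equation}
Here $d_H$ is the Hausdorff distance, and in the second formula $0\leq s\leq1$ and $t,t+s\in\xi(R)$. Hence, for levels in $\xi(R)\cap[0,w]$, the section $\hat R_t$ is the limit of $R_t$, and
\begin{equation}\label{lim}\hat R_{t+s}-sA'=\hat R_t-sA.\end{equation}
For such a level $t$, the functional $v$ of Lemma \ref{slope} has $\max_{R_t}v=\max_Rv$ and $\min_{P_t}v=\min_Pv+o(1)$. By (\ref{dp}), $\max_{R_t}\eta-\min_{P_t}\eta\geq\frac1{36}-o(1)$. So eventually
\begin{equation}\label{rob}R_t\text{ meets }P_t+\tau\text{ for all horizontal }\tau\text{ with }\|\tau\|\leq\tfrac1{40}.\end{equation}

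\medskip
\emph{Step 2. The sections at interior integer levels.}

\begin{claim}\label{sec} Let $t\in\xi(R)$ be an integer with $0<t<w$. Then $\hat R_t$ meets the interior of $\hat P_t$, and $\dim\hat R_t\leq1$. If $t$ is an endpoint of $\xi(R)$, then $\dim\hat R_t=1$, and the direction of $\hat R_t$ lies in the linear span of $A-A$ and in that of $A'-A'$.
\end{claim}

\begin{proof} By (\ref{rob}) there is a point $y\in\hat R_t\cap\inte\hat P_t$. Since the pairs are bad, no interior point of $\hat P_t$ is a limit of lattice points of $R_t$. The horizontal lattice becomes dense, so $\dim\hat R_t\leq1$.

Let $t$ be the top level of $R$; the other case is symmetric. Then $R_t$ is a lattice polytope adapted to $P_0$, and $y$ is a limit of points of its boundary in the plane. Each of these lies between consecutive lattice points of an edge of $R_t$. The difference $u$ of these lattice points is an edge vector of $P_0$, and it cannot tend to zero. So we may assume that it tends to a nonzero vector, which is parallel to $\hat R_t$ and lies in the span of $A-A$.

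Go from a vertex of this edge of $P_0$ to a vertex of $P_w$ along at most $w$ ascending edges. At each step the basis of edge vectors changes as described before (\ref{loc}). Here $|a_i|\leq2w$, because $|\xi|\leq w$ on all edge vectors. So $u$ is a combination, with bounded coefficients, of the edge vectors $u_i$ at a vertex of $P_w$. In the dual coordinates $w-\xi=\sum|\xi(u_i)|x_i$. If $\xi(u_i)\neq0$, then $w_{x_i}\leq w$, so $x_i=w-\xi$. Thus $P_w$ is a facet, and only its two edge vectors occur in $u$. The limit of $u$ therefore lies in the span of $A'-A'$.
\end{proof}

The same argument shows that $P_0$ is a facet. By (\ref{dp}) the top level of $R$ is at least $1$ and its bottom level is at most $w-1$.

\medskip
\emph{Step 3. $\hat P$ is not a tetrahedron.} Suppose it is. Then $A,A'$ are a triangle and a point in some order, or two non-parallel segments. By Claim \ref{sec} no endpoint of $\xi(R)$ lies strictly between $0$ and $w$, so $\xi(R)\supseteq[0,w]$. We show that $\dim\hat R_1=2$, contradicting the claim. For a triangle and a point this follows from (\ref{lim}) with $s=1$ and $t=0$ or $1$.

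For two segments, choose a horizontal functional $\eta$ which is constant on $A'$ and not on $A$. Let $q$ maximize $\eta$ on $R_1$ and let $a$ minimize it on $A$. By (\ref{lin}), $q-a$ is within $o(1)$ of a translate $\sigma\subseteq R_2-A'$ of $-A'$. Each point of $\sigma$ is within $o(1)$ of some $q'-a'$ with $q'\in R_1$ and $a'\in A$. Comparing the values of $\eta$ shows that $a'=a+o(1)$. So an $o(1)$-neighborhood of $R_1$ contains a translate of $A'$ on the line $\eta=\max_{R_1}\eta$. It contains one on the line $\eta=\min_{R_1}\eta$ for the same reason, and by convexity one through every point of $R_1$. Hence $\hat R_1$ contains a segment parallel to $A'$. Using $R_0$ in place of $R_2$, it also contains a segment parallel to $A$.

\medskip
\emph{Step 4. The final contradiction.} By Claim \ref{fat}, $\hat R$ has interior points. By Claim \ref{sec} the interval $\xi(R)\cap[0,w]$ has no integer in its interior, so it equals $[t-1,t]$ for some integer $t$. If $t=1$, then $F^\xi(R)$ meets the first layer of the facet $P_0$ by (\ref{rob}), against Lemma \ref{low}. The case $t=w$ is symmetric. Hence $\xi(R)=[t-1,t]\subseteq[1,w-1]$, and both $\hat R_{t-1}$ and $\hat R_t$ are one-dimensional.

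By (\ref{lim}) the width of $\hat R_s$ for a given horizontal functional is either infinite for all $s$ or an affine function of $s$. So $\hat R_{t-1}$ and $\hat R_t$ are not parallel, since otherwise $\hat R$ would have no interior. For the same reason they are bounded segments. By Claim \ref{sec}, $A'$ is two-dimensional.

In $\hat R_t-A'=\hat R_{t-1}-A$, compare the faces cut out by the two unit functionals constant on $\hat R_t$. Both corresponding faces of $A$ are at least as long as $\hat R_t$, so $\hat R_t$ is a Minkowski summand of $A$. Since $1\leq t\leq w-1$, (\ref{lin}) gives $\hat P_t=\hat R_t+C$ with $C$ two-dimensional, and $\inte\hat P_t=\hat R_t+\inte C$. By Claim \ref{sec} the segment $\hat R_t$ meets its own translate $\hat R_t+c$ for some $c\in\inte C$. One of its endpoints then lies in this translate, hence in $\inte\hat P_t$. This endpoint is a limit of vertices of $R_t$, which are lattice points. So $P\cap R$ eventually contains a lattice point. This contradiction completes the proof of Theorem \ref{t1}.\qed

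\section{Lattice Points in Plane Convex Sets}

It remains to prove Theorem \ref{t3}. Step 1 below is a version of \cite[Proposition 2.1]{hnps}. Step 2 replaces the wedge argument of that paper, because our chords need not have lattice endpoints and may cross the boundary of $G$.

\begin{proof}[Proof of Theorem \ref{t3}] If $G$ is a point there is nothing to prove. If $G$ is a segment, the hypothesis for $\pm\eta$ and convexity show that the chord of $C$ on the line of $G$ has length at least one, which suffices. So let $\dim G=2$ and suppose that $C\cap G$ contains no lattice point.

If an edge $e$ of $G$ meets $C$, then the chord of $C$ on the line of $e$ lies strictly between two consecutive lattice points of $e$. We call the part of $C$ strictly beyond this line the \emph{cap} of $e$. Joining a point of $C\setminus G$ to a point of $C\cap G$ shows that it lies in exactly one cap.

\medskip
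\emph{Step 1. At most two caps contain lattice points.} Suppose $z_1,z_2,z_3$ are lattice points in three different caps. They are not collinear, since the complement of a cap in $C$ is convex. Choose them so that their triangle has minimal area. It is then unimodular, because any further lattice point in it could replace a vertex. Let $\lambda_i$ be the barycentric coordinates.

The polygon $G$ meets all three sides of the triangle and contains no $z_i$. So it misses the three cones $\{\lambda_j\leq0,\lambda_k\leq0\}$. Each lattice point of $G$ thus has one negative coordinate and two coordinates at least $1$. Suppose $\lambda_1<0$ at one lattice point of $G$ and $\lambda_2<0$ at another. On the segment between them $\lambda_1+\lambda_2\leq0$, and $\lambda_1$ vanishes somewhere, so the segment meets one of the cones. Hence the same coordinate is negative on all of $G$, which is absurd.

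\medskip
\emph{Step 2. Two caps are impossible.} By hypothesis $C$ contains a lattice point, say in the cap of $e_1$. The hypothesis also gives a segment $\sigma_1\subset C$ of length one, parallel to $e_1$, on a lattice line on the inner side of $e_1$. Its lattice points lie in the cap of a second edge $e_2$. By Step 1, the lattice points of the corresponding segment $\sigma_2$ lie in the cap of $e_1$. The edges $e_1,e_2$ are not parallel, since otherwise the chord on $e_1$ would have length at least one.

Choose affine coordinates in which $e_1\subset\{y=0\}$, $e_2\subset\{x=0\}$, $G\subset\{x,y\leq0\}$, and the edge vectors of $e_1,e_2$ are the unit vectors. The two caps are $C\cap\{y>0\}$ and $C\cap\{x>0\}$, and
\[\sigma_1=[\alpha-1,\alpha]\times\{-s'\},\qquad\sigma_2=\{-s\}\times[\beta-1,\beta]\]
with $\alpha,\beta,s,s'>0$. By symmetry we assume $\alpha+s\geq\beta+s'$.

If $\beta-1\geq-s'$, then $C$ contains $(-s,\beta-1)$ and the point $(-s+\frac{\alpha+s}{\beta+s'},\beta-1)$ of the segment from $(-s,\beta)$ to $(\alpha,-s')$. So all horizontal chords of $C$ with $-s'\leq y\leq\beta-1$ have length at least one. In particular $\beta-1<0$ in every case. Take a lattice point $z_1\in C$ on the highest horizontal lattice line in this range, or on $\sigma_1$ if the range is empty. Then $z_1$ lies in the cap of $e_2$, and no lattice point has $y(z_1)<y\leq\beta-1$.

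Let $z_2$ be a lattice point of $\sigma_2$, and let $T$ be the triangle with vertices $z_1$, $z_2$ and $(x(z_2),y(z_1))$. A lattice point of $T$ with $y>y(z_1)$ has $\beta-1<y\leq\beta$. It lies horizontally between $\sigma_2$ and $[z_1,z_2]$, and hence belongs to $C$.

Choose lattice points $z,z'\in T$, in the caps of $e_1$ and $e_2$ respectively, with $y(z)-y(z')$ minimal. Let $p$ be the lattice point of $e_1$ immediately to the right of $C\cap e_1$. The segment $[z,z']$ crosses $y=0$ to the left of $p$. So $p$ lies in the interior of the axis-parallel rectangle with diagonal $[z,z']$, above the diagonal. The lattice point $z+z'-p$ then lies in the interior of this rectangle, below the diagonal. It belongs to $T$ and has $y>y(z_1)$, so it lies in $C$ and thus in one of the two caps. Replacing $z$ or $z'$ by it decreases $y(z)-y(z')$, a contradiction.
\end{proof}

\end{document}
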